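\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newcommand{\T}{\mathbb{T}^{2}}
\newcommand{\Le}{\mathbb{P}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ho}{\mathcal{C}}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Global well-posedness below the Lions exponent]{Global well-posedness and ergodicity for two-dimensional Navier-Stokes equations with space-time white noise and diffusion weaker than a full Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Navier-Stokes equations with diffusion $(-\Delta)^{m}$, forced by space-time white noise. For $m<1$ the energy is supercritical, the enstrophy is infinite, and no invariant measure is known explicitly. For every $m\in(\frac45,1)$, which is the whole range below the Lions exponent where the Da Prato-Debussche method gives local solutions, we prove global well-posedness, moment bounds uniform in time, and exponential mixing in total variation. The proof extracts from the solution a remainder of finite enstrophy by letting the solution itself transport the noise.
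\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation from physics}
Fluids stirred at all scales by a Gaussian force with a power-law spectrum have served as models of turbulence since the work of Forster, Nelson, and Stephen \cite{FNS77}. In two dimensions the nonlinearity conserves the enstrophy as well as the energy. This second invariant underlies Kraichnan's theory \cite{K67}, and it is the reason why a smoothly forced planar flow stays regular however weak the dissipation is. When the stirring is rough, both invariants are infinite. We show that the enstrophy nevertheless continues to prevent singularities, in a regime where the energy is too weak to do so.

\subsection{Previous results}
On $\T\triangleq[-\pi,\pi]^{2}$ we study
\begin{equation}\label{eq}
du+(-\Delta)^{m}u\,dt+\dv(u\otimes u)\,dt+\nabla\pi\,dt=G\,dW,\qquad \nabla\cdot u=0,\qquad u(0)=\uin .
\end{equation}
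Here $W$ is a cylindrical Wiener process on the mean-zero, divergence-free fields in $L^{2}(\T)$, and $G$ is a Fourier multiplier with a real, even symbol $g$. A constant symbol corresponds to space-time white noise (STWN). The energy is critical at the Lions exponent $m=1$ \cite{L69} and supercritical for $m<1$.

Below the Lions exponent, finite energy does not determine the solution. Yamazaki \cite{Y22} proved non-uniqueness in law for \eqref{eq} for every $m\in(0,1)$ with spatially regular noise, and Albritton and Colombo \cite{AC23} proved non-uniqueness of Leray solutions with a deterministic force. In three dimensions, non-uniqueness of Leray-Hopf solutions has recently been obtained without any force \cite{HWY25,HQSZ26}. On the other hand, the vorticity equation gives global well-posedness of \eqref{eq} for every $m>0$ when the data and the noise are smooth \cite{CGV14}; see \cite{GR26} for recent results with multiplicative noise. These arguments need the vorticity to be a function.

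With STWN, even the velocity is only a distribution, of regularity just below $m-1$. The equation is locally subcritical for $m>\frac23$, and subtracting the stochastic convolution suffices for a local theory when $m>\frac45$. For $m=1$, Da Prato and Debussche \cite{DD02} obtained global solutions from the explicit Gaussian invariant measure. Hairer and Rosati \cite{HR24} replaced that measure by an energy estimate. Hairer and Zhao \cite{HZ24} proved bounds uniform in time and exponential mixing for noise of the same regularity whose intensity is small at high frequencies. Yamazaki \cite{Y25} carried the approach of \cite{HR24} to three dimensions, at the Lions exponent $\frac54$. Other diffusion exponents can be treated when the noise is tuned so that a Gaussian measure is invariant (e.g., \cite{GJ13,GT20}); this is not the case for \eqref{eq} with STWN and $m<1$. Convex integration also gives global solutions with singular noise, but they are not unique \cite{HZZ23,LZ24}.

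Two obstructions have been singled out in this literature. Dong and Yamazaki \cite[Section 2.1]{DY26} observe that the approach of \cite{HR24} seems to require both an at most logarithmic renormalization and a diffusion that is at least energy-critical. Hairer and Zhao \cite[Section 1]{HZ24} point out that it is not known how to exploit the enstrophy, because the solution is so far below $H^{1}$. For \eqref{eq} with STWN and $m<1$, the Wick square diverges like a power and the energy is supercritical. We prove global well-posedness in this setting by means of an enstrophy estimate.

\begin{remark}\label{rem:ideas}
The proof has three ingredients.

First, if $z$ is the stochastic convolution, the equation for $u-z$ contains $(u-z)\cdot\nabla z$. A large velocity makes this term large even if it merely translates $z$, and the weak diffusion cannot absorb it. We therefore do not subtract $z$. Instead, we let the lower frequencies of $u$ transport each dyadic piece of the noise. Transport preserves $L^{p}$ norms, so the resulting field $Y$ obeys bounds that do not depend on $u$. The remainder then interacts with the higher frequencies of $Y$ only through its gradient.

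Second, $Y$ is not Gaussian, so Wick calculus does not apply to $Y\otimes Y$. We use It\^o's formula to write the resonant part of this product as a material derivative, a martingale, a constant, and an error that again involves only velocity gradients.

Third, the force that remains is still too rough for an enstrophy estimate. We truncate each of its dyadic pieces pointwise and absorb the truncated part into a small H\"older continuous field. The excess is nonzero only where the gradient of the remainder is large. It is absorbed by the diffusion in the energy estimate, and by the diffusion and the energy together in the enstrophy estimate.

The idea of passing part of the noise to the remainder and applying It\^o's formula to it comes from \cite{HZ24}. Stochastic objects adapted to the solution were used for a different equation in \cite{BC24}. The second step combines a normal form in the sense of \cite{S85} with the It\^o trick of \cite{GJ13}.
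\end{remark}

\section{Statement of main results}
The H\"older-Besov spaces $\Ho^{s}$ and the notion of solution, which is that of Da Prato and Debussche, are recalled in Section \ref{sec:pre}. We write $P_{t}(\uin,\cdot)$ for the law of $u(t)$.

\subsection{The case of space-time white noise}
\begin{theorem}\label{thm:white}
Suppose that $m\in(\frac45,1)$, that $g$ is a nonzero constant of any size, and that $1-m<\alpha_{0}<\frac{2m-1}{3}$. Then for every $\uin\in\Ho^{-\alpha_{0}}$, equation \eqref{eq} has a pathwise unique global solution $u\in C([0,\infty);\Ho^{-\alpha_{0}})$, and
\[
\sup_{t\geq1}\E\nm{u(t)}_{\Ho^{-\alpha_{0}}}^{n}<\infty\qquad\text{for all }n\in\mathbb{N}.
\]
There is exactly one invariant probability measure $\nu$, and there are $C,c>0$ such that
\begin{equation}\label{mix}
\nm{P_{t}(\uin,\cdot)-\nu}_{\mathrm{TV}}\leq C(1+\nm{\uin}_{\Ho^{-\alpha_{0}}})e^{-ct}\qquad\text{for all }t\geq0,\ \uin\in\Ho^{-\alpha_{0}}.
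\end{equation}
\end{theorem}

\subsection{The case of a colored noise}
More generally, we assume
\begin{equation}\label{hyp}
|g(k)|\leq C_{G}|k|^{\sigma+m-1},\qquad 0<\sigma<\alpha_{0}<\sigma_{\ast}(m)\triangleq\min\Big\{\frac{2m-1}{3},\ m-\frac{1}{1+m}\Big\}.
\end{equation}
Thus the noise may produce a velocity of regularity just below $-\sigma$. We have $\sigma_{\ast}(m)>0$ exactly when $m>\frac{\sqrt5-1}{2}$, and $\sigma_{\ast}(m)=\frac{2m-1}{3}$ when $m\geq\sqrt3-1$.

\begin{theorem}\label{thm:global}
Suppose that $m\in(\frac{\sqrt5-1}{2},1)$ and that \eqref{hyp} holds. Then for every $\uin\in\Ho^{-\alpha_{0}}$, equation \eqref{eq} has a pathwise unique global solution. It is the limit in probability, in $C([0,T];\Ho^{-\alpha_{0}})$ for every $T$, of the classical solutions with smoothly truncated noise and data. For every $n\in\mathbb{N}$ there are $C,c,\gamma>0$, independent of $\uin$, such that
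\begin{equation}\label{mom}
\E\nm{u(t)}_{\Ho^{-\alpha_{0}}}^{n}\leq C\big(1+e^{-ct}(1+\nm{\uin}_{\Ho^{-\alpha_{0}}})^{\gamma}\big)\qquad\text{for all }t\geq1 .
\end{equation}
The solutions form a Feller Markov process. It has an invariant probability measure, and every such measure has finite moments of all orders.
\end{theorem}

\begin{theorem}\label{thm:mix}
Suppose in addition that $\inf_{k\neq0}|g(k)|>0$. Then the invariant probability measure $\nu$ is unique and \eqref{mix} holds.
\end{theorem}

Theorem \ref{thm:white} is the case $\sigma=1-m$ of Theorems \ref{thm:global}-\ref{thm:mix}, because $1-m<\frac{2m-1}{3}$ is equivalent to $m>\frac45$.

\begin{remark}
To the best of our knowledge, this is the first global well-posedness result below the Lions exponent for Navier-Stokes equations with a distribution-valued velocity and no explicit invariant measure. It does not conflict with \cite{Y22}, whose solutions are not required to have the H\"older regularity in Definition \ref{def}. We do not cover the whole subcritical regime: for STWN, the range $\frac23<m\leq\frac45$ remains open.
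\end{remark}

Section \ref{sec:pre} collects notation and linear estimates. Theorem \ref{thm:global} is proved in Section \ref{sec:global} and Theorem \ref{thm:mix} in Section \ref{sec:mix}. The standard local theory is placed in the Appendix.

\section{Preliminaries}\label{sec:pre}
We set $A\triangleq(-\Delta)^{m}$ and $\lambda_{j}\triangleq2^{j}$. The Leray projection onto mean-zero, divergence-free fields is $\Le$, and $B(f,h)\triangleq\Le\dv(f\otimes h)$, with the convention that $B(f,h)=\Le(f\cdot\nabla h)$ when $\nabla\cdot f=0$. For mean-zero $f$ we write $\nm{f}_{H^{s}}\triangleq\nm{(-\Delta)^{s/2}f}_{L^{2}}$.

Let $(\Delta_{j})_{j\geq0}$ be a smooth Littlewood-Paley decomposition of mean-zero distributions, where $\Delta_{j}$ has symbol $\varphi(k/\lambda_{j})$ and $\varphi\geq0$ is radial and supported in $\{\frac12\leq|\xi|\leq2\}$. We put $S_{j}\triangleq\sum_{0\leq i\leq j}\Delta_{i}$, which is zero for $j<0$. Fix a smooth radial $\tilde\varphi$ supported in $\{\frac14\leq|\xi|\leq4\}$ and equal to one on the support of $\varphi$, and set
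\[
\Pi_{j}\triangleq\Le\,\tilde\varphi(D/\lambda_{j}),\qquad \mathcal{R}_{j}\triangleq\Delta_{j}\Le\dv ,\qquad \nm{f}_{\Ho^{s}}\triangleq\sup_{j}\lambda_{j}^{s}\nm{\Delta_{j}f}_{L^{\infty}}.
\]
The space $\Ho^{s}$ is the completion in this norm of the mean-zero, divergence-free trigonometric polynomials. We use Bernstein's inequalities freely, as well as the estimates (see \cite[Chapter 2]{BCD11})
\begin{equation}\label{prod}
\nm{f\otimes h}_{\Ho^{-\alpha}}\lesssim\nm{f}_{\Ho^{\beta}}\nm{h}_{\Ho^{-\alpha}}\quad(0<\alpha<\beta),\qquad
\nm{e^{-tA}f}_{\Ho^{s+a}}\lesssim t^{-\frac{a}{2m}}\nm{f}_{\Ho^{s}}\quad(a\geq0).
\end{equation}

Assume \eqref{hyp}; in particular $2m>1$. We call $(\alpha,\beta)$ \emph{admissible} if
\begin{equation}\label{adm}
\sigma<\alpha<\beta<2m-1-2\alpha .
\end{equation}
For such a pair let $\mu\triangleq\frac{\alpha+\beta}{2m}<\frac12$, and let $\mathcal{X}_{T}$ be the space of $y\in C([0,T];\Ho^{-\alpha})\cap C((0,T];\Ho^{\beta})$ with finite norm $\sup_{t\leq T}(\nm{y(t)}_{\Ho^{-\alpha}}+t^{\mu}\nm{y(t)}_{\Ho^{\beta}})$. Define $z(t)\triangleq\int_{0}^{t}e^{-(t-s)A}G\,dW(s)$ and $\mathfrak{z}\triangleq\lim_{N\to\infty}B(S_{N}z,S_{N}z)$.

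\begin{define}\label{def}
An adapted process $u$ is a solution of \eqref{eq} on $[0,T]$ with $\uin\in\Ho^{-\alpha}$ if $y\triangleq u-z$ belongs to $\mathcal{X}_{T}$ and
\begin{equation}\label{mild}
y(t)=e^{-tA}\uin-\int_{0}^{t}e^{-(t-s)A}\big(\mathfrak{z}+B(y,z)+B(z,y)+B(y,y)\big)(s)\,ds .
\end{equation}
\end{define}

Let $u_{N}$ solve \eqref{eq} with $G$ and $\uin$ replaced by $S_{N}G$ and $S_{N}\uin$. With finitely many forced modes and smooth data, the solution is global and smooth in $x$; see \cite{CGV14}.

\begin{lemma}\label{lem:local}
Let $(\alpha,\beta)$ be admissible. Then $(S_{N}z,B(S_{N}z,S_{N}z))$ converges in probability to $(z,\mathfrak{z})$ in $C([0,T];\Ho^{-\alpha}\times\Ho^{-1-2\alpha})$ for every $T$. For each $(\uin,z,\mathfrak{z})$, equation \eqref{mild} has a unique maximal solution on an interval $[0,T^{\ast})$, and $\nm{y(t)}_{\Ho^{-\alpha}}\to\infty$ as $t\to T^{\ast}$ if $T^{\ast}<\infty$. For $T<T^{\ast}$, nearby triples have solutions on $[0,T]$, which depend continuously on the triple in $C([0,T];\Ho^{-\alpha})$.
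\end{lemma}

In particular $u_{N}\to u$ before time $T^{\ast}$, so solutions defined with different admissible pairs agree as long as both exist.

\begin{lemma}\label{lem:comm}
Let $\mathcal{T}$ be a Fourier multiplier with a Schwartz kernel $K$ on $\mathbb{R}^{2}$, and let $b$ be divergence-free. Suppose that $K$ and $b$ have spectrum in $\{|\xi|\leq 4\lambda_{j}\}$. Then for $\ell,p\in[2,\infty]$,
\[
\nm{[b\cdot\nabla,\mathcal{T}]f}_{L^{\ell}}\lesssim\nm{|x|\nabla K}_{L^{1}(\mathbb{R}^{2})}\,\nm{\nabla b}_{L^{\ell}}\,\lambda_{j}^{2/p}\nm{f}_{L^{p}} .
\]
The first factor is $O(e^{-cs\lambda_{j}^{2m}})$ for $\mathcal{T}=e^{-sA}\Pi_{j}$, as is $\nm{K}_{L^{1}}$, and it is $O(\lambda_{j})$ for $\mathcal{T}=\mathcal{R}_{j}$.
\end{lemma}
\begin{proof}
The commutator equals $\int_{\mathbb{R}^{2}}((b(x)-b(x-y))\cdot\nabla K(y))f(x-y)\,dy$. H\"older's inequality bounds it in $L^{\ell'}$, where $\frac{1}{\ell'}=\frac1\ell+\frac1p$. Its spectrum lies in $\{|\xi|\leq8\lambda_{j}\}$, so Bernstein's inequality gives the claim. The kernel bounds follow by rescaling the symbols to the unit annulus.
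\end{proof}

Transport destroys frequency localization. We therefore add to $A$ a damping that $\Pi_{j}$ does not see. This device is modeled on the proof of the frequency localized Bernstein inequality in \cite{Li13}. Fix a smooth radial $\phi$ supported in $\{|\xi|<\frac14\}$ with $\phi(0)=1$, and set
\[
\mathcal{L}_{j}\triangleq A+c_{0}\lambda_{j}^{2m}\phi(D/\lambda_{j}),\qquad\text{so that}\qquad\Pi_{j}\mathcal{L}_{j}=A\Pi_{j}.
\]

\begin{lemma}\label{lem:coer}
For $c_{0}>0$ small, depending only on $m$ and $\phi$, every smooth $f:\T\to\mathbb{R}^{2}$ satisfies
\[
\int_{\T}|f|^{p-2}f\cdot\mathcal{L}_{j}f\,dx\geq c_{0}\lambda_{j}^{2m}\nm{f}_{L^{p}}^{p}\qquad(2\leq p<\infty,\ j\geq0).
\]
Consequently, if $b$ is continuous in time, smooth in $x$ and divergence-free, $F$ is continuous, and $\partial_{t}\theta+b\cdot\nabla\theta+\mathcal{L}_{j}\theta=F$ with $\theta(0)=0$, then
\begin{equation}\label{maxp}
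\nm{\theta(t)}_{L^{\infty}}\leq\int_{0}^{t}e^{-c_{0}\lambda_{j}^{2m}(t-s)}\nm{F(s)}_{L^{\infty}}\,ds .
\end{equation}
\end{lemma}
\begin{proof}
Let $\check\phi$ be the kernel of $\phi(D)$; it has integral one. The singular integral formula for $A$ gives
\[
\mathcal{L}_{j}f(x)=c_{0}\lambda_{j}^{2m}f(x)+\mathrm{p.v.}\int_{\mathbb{R}^{2}}(f(x)-f(x-y))\Big(\frac{c_{m}}{|y|^{2+2m}}-c_{0}\lambda_{j}^{2+2m}\check\phi(\lambda_{j}y)\Big)dy .
\]
The last bracket is nonnegative if $c_{0}|y|^{2+2m}|\check\phi(y)|\leq c_{m}$ for all $y$. By H\"older's inequality, $\int|f|^{p-2}f\cdot(f-f(\cdot-y))\,dx\geq0$. This proves the first claim. The second follows from the $L^{p}$ estimate as $p\to\infty$, after approximating $F$ by smooth functions.
\end{proof}

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. For an even integer $p\geq4$ we write $|f|_{j}\triangleq\lambda_{j}^{2/p}\nm{f}_{L^{p}}$.

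\begin{lemma}\label{lem:spde}
Let $b$ be a continuous adapted process and $M$ a continuous martingale, both with values in a finite-dimensional space of $\mathbb{R}^{2}$-valued trigonometric polynomials. Assume that $\nabla\cdot b=0$ and that the quadratic variation satisfies $d\langle\langle M(x)\rangle\rangle\leq\varsigma^{2}dt$ for all $x$. Let $a>0$, and let $\eta(0)$ be a deterministic trigonometric polynomial with $|\eta(0)|_{j}\leq a$. Then
\[
d\eta+(b\cdot\nabla\eta+\mathcal{L}_{j}\eta)\,dt=\chi(|\eta|_{j}/a)\,dM
\]
has a unique global solution, smooth in $x$. Almost surely $|\eta(t)|_{j}\leq2a$ for all $t$, and
\[
\E\nm{\eta(t)}_{L^{p}}^{p}\leq e^{-c_{0}\lambda_{j}^{2m}t}\nm{\eta(0)}_{L^{p}}^{p}+C_{p}(\varsigma\lambda_{j}^{-m})^{p},
\]
where $C_{p}$ does not depend on $b$, $j$ or $a$.
\end{lemma}
\begin{proof}
Since $2m>1$, the transport term is of lower order than $A$. The noise coefficient is bounded and Lipschitz on $H^{s}$ for every $s\geq1$. Hence, after stopping when $b$ is large, existence and uniqueness in each $H^{s}$ follow from the usual contraction argument \cite[Chapter 7]{DZ14}. In It\^o's formula for $\nm{\eta}_{L^{p}}^{p}$ the transport term vanishes. By Lemma \ref{lem:coer} the drift is at most
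\[
-pc_{0}\lambda_{j}^{2m}\nm{\eta}_{L^{p}}^{p}+C_{p}\,\chi(|\eta|_{j}/a)^{2}\varsigma^{2}\nm{\eta}_{L^{p}}^{p-2}.
\]
On any time interval where $|\eta|_{j}>2a$ the noise is off and the norm decreases. By continuity, there is no such interval. The martingale term is therefore a true martingale, and Young's and Gronwall's inequalities give the moment bound.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:global} assuming Proposition \ref{prop}}

\begin{proposition}\label{prop}
Assume the hypotheses of Theorem \ref{thm:global}. There is an admissible pair $(\alpha,\beta)$ with $\alpha>\alpha_{0}$ such that the following holds. Suppose that $g$ is finitely supported and $\uin$ is a trigonometric polynomial, and put $R\triangleq1+\nm{\uin}_{\Ho^{-\alpha_{0}}}$. Then for every $n\geq2$ the smooth solution $u$ satisfies \eqref{mom} and
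\begin{equation}\label{tail}
\Pb\Big(\sup_{t\leq T}\nm{u(t)}_{\Ho^{-\alpha}}>L\Big)\leq\frac{C(R^{\gamma}+T)}{L}\qquad\text{for all }T,L>0.
\end{equation}
The constants $C,c,\gamma$ depend only on $m,\sigma,\alpha_{0},n$ and $C_{G}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:global} assuming Proposition \ref{prop}]
The proposition applies to $u_{N}$, uniformly in $N$. Apply Lemma \ref{lem:local} with the pair $(\alpha,\beta)$, and pass to a subsequence along which the stochastic objects converge almost surely. On $\{T^{\ast}\leq T\}$ we then have $\sup_{t\leq T}\nm{u_{N}(t)}_{\Ho^{-\alpha}}\to\infty$. By \eqref{tail} and Fatou's lemma this event is null, so $T^{\ast}=\infty$ almost surely. Since $y\in C((0,\infty);\Ho^{\beta})$, the solution defined with an admissible pair $(\alpha_{0},\beta_{0})$ cannot blow up either. Lemma \ref{lem:local} gives $u_{N}\to u$ in $C([0,T];\Ho^{-\alpha_{0}})$ in probability. Fatou's lemma transfers \eqref{mom} and \eqref{tail} to $u$, and the case $n=1$ of \eqref{mom} follows from $n=2$.

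Continuous dependence gives the Feller property and allows the Markov property of $u_{N}$ to pass to the limit. Take $\uin=0$ and use \eqref{mom} with an exponent in $(\sigma,\alpha_{0})$ in place of $\alpha_{0}$. The laws of $u(t)$, $t\geq1$, are then tight in $\Ho^{-\alpha_{0}}$, and the Krylov-Bogoliubov theorem yields an invariant measure. If $\nu$ is any invariant probability measure, then \eqref{mom} gives
\[
\int\nm{f}_{\Ho^{-\alpha_{0}}}^{n}\wedge L\,d\nu\leq\int \big[C(1+e^{-ct}(1+\nm{f}_{\Ho^{-\alpha_{0}}})^{\gamma})\big]\wedge L\,d\nu .
\]
Letting $t\to\infty$ and then $L\to\infty$ bounds the $n$-th moment of $\nu$ by $C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
We shall write $u=v+w$, where $v$ is small in $\Ho^{-\alpha}$ at all times and $w$ obeys energy and enstrophy estimates.

\subsubsection{Choice of parameters}
The inequality $\alpha_{0}<m-\frac{1}{1+m}$ is equivalent to $2(1-m+\alpha_{0})<m(2m-2\alpha_{0})$. By \eqref{hyp} we can therefore choose $\beta>\alpha>\alpha_{0}$ so close to $\alpha_{0}$ that $(\alpha,\beta)$ is admissible and there is an $r$ with
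\begin{equation}\label{r}
2<r<2+m,\qquad (r-2)(2m-\alpha-\beta)>2(1-m+\alpha).
\end{equation}
We define
\[
\vartheta\triangleq\frac{2-2/r}{1+m},\qquad\kappa\triangleq\frac{2r(1-\vartheta)}{2-r\vartheta},\qquad\alpha_{1}\triangleq\frac{\alpha_{0}+\alpha}{2}.
\]
The condition $r<2+m$ says exactly that $r\vartheta<2$, and $\kappa>2$ because $r>2$. Next we set
\[
\epsilon_{0}\triangleq\min\{\alpha-\alpha_{1},\ \alpha_{0}-\sigma,\ 2m-1-2\alpha-\beta\}>0
\]
and fix an even integer $p$ with $p\epsilon_{0}\geq2+4\kappa n$. Finally, $\delta\in(0,1)$ is a small constant, to be fixed last. Implicit constants never depend on $\uin$, on the support of $g$, on time or on the sample point. They depend on $\delta$ only where indicated by $\lesssim_{\delta}$.

Let $j_{0}\geq0$ be the least integer with $4\pi^{2}R\leq\delta\lambda_{j_{0}}^{\alpha_{1}-\alpha_{0}}$. Then $\nm{\Delta_{j}\uin}_{L^{p}}\leq\delta\lambda_{j}^{\alpha_{1}}$ for $j\geq j_{0}$. The $j$-th piece of $v$ will be transported by
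\[
b_{j}\triangleq S_{j-4}u ,
\]
which has spectrum in $\{|k|\leq\lambda_{j}/8\}$.

\subsubsection{Transported noise}
For $j\geq0$ let $\eta_{j}$ solve
\begin{equation}\label{eta}
d\eta_{j}+(b_{j}\cdot\nabla\eta_{j}+\mathcal{L}_{j}\eta_{j})\,dt=\chi_{j}\Delta_{j}G\,dW,\qquad\eta_{j}(0)=1_{j\geq j_{0}}\Delta_{j}\uin,
\end{equation}
where $\chi_{j}\triangleq\chi(|\eta_{j}|_{j}/(\delta\lambda_{j}^{\alpha}))$. By \eqref{hyp}, Lemma \ref{lem:spde} applies with $\varsigma\lesssim\lambda_{j}^{\sigma+m}$. It gives
\begin{equation}\label{etab}
|\eta_{j}(t)|_{j}\leq2\delta\lambda_{j}^{\alpha},\qquad
\E\nm{\eta_{j}(t)}_{L^{p}}^{p}\lesssim e^{-c_{0}\lambda_{j}^{2m}t}\lambda_{j}^{\alpha_{1}p}+\lambda_{j}^{\sigma p}.
\end{equation}
Chebyshev's inequality then yields
\begin{equation}\label{off1}
\Pb(\chi_{j}(t)<1)\lesssim_{\delta}\lambda_{j}^{2-p\epsilon_{0}} .
\end{equation}
Only finitely many $\eta_{j}$ are nonzero. We set
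\[
Y_{j}\triangleq\Pi_{j}\eta_{j},\qquad Y\triangleq\sum_{j}Y_{j},\qquad Y\odot Y\triangleq\sum_{|i-j|\leq4}Y_{i}\otimes Y_{j}.
\]

\subsubsection{Normal form}
For $s\geq0$ let $Y_{j}^{s}\triangleq e^{-sA}Y_{j}$. For a divergence-free field $f$ let $\Gamma_{j}^{s}[f]\triangleq[S_{j-4}f\cdot\nabla,e^{-sA}\Pi_{j}]\eta_{j}$. By \eqref{etab} and Lemma \ref{lem:comm}, for $\ell\in[2,\infty]$,
\begin{equation}\label{Ys}
\nm{Y_{j}^{s}}_{L^{\infty}}\lesssim\delta\lambda_{j}^{\alpha}e^{-cs\lambda_{j}^{2m}},\qquad
\nm{\Gamma_{j}^{s}[f]}_{L^{\ell}}\lesssim\delta\lambda_{j}^{\alpha}e^{-cs\lambda_{j}^{2m}}\nm{\nabla S_{j-4}f}_{L^{\ell}} .
\end{equation}
Applying $e^{-sA}\Pi_{j}$ to \eqref{eta} gives
\[
dY_{j}^{s}+(b_{j}\cdot\nabla Y_{j}^{s}-\partial_{s}Y_{j}^{s})\,dt=\Gamma_{j}^{s}[u]\,dt+\chi_{j}e^{-sA}\Delta_{j}G\,dW .
\]
For $|i-j|\leq4$ define $H_{ij}\triangleq\int_{0}^{\infty}Y_{i}^{s}\otimes Y_{j}^{s}\,ds$. We apply It\^o's product rule and use $\int_{0}^{\infty}\partial_{s}(Y_{i}^{s}\otimes Y_{j}^{s})\,ds=-Y_{i}\otimes Y_{j}$ to obtain
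\begin{equation}\label{H}
dH_{ij}+(b_{j}\cdot\nabla H_{ij}+Y_{i}\otimes Y_{j})\,dt=(E_{ij}[u]+c_{ij})\,dt+dM_{ij},
\end{equation}
where
\begin{align*}
E_{ij}[f]&\triangleq\int_{0}^{\infty}\Big\{\big(\Gamma_{i}^{s}[f]+(S_{j-4}f-S_{i-4}f)\cdot\nabla Y_{i}^{s}\big)\otimes Y_{j}^{s}+Y_{i}^{s}\otimes\Gamma_{j}^{s}[f]\Big\}ds,\\
dM_{ij}&\triangleq\int_{0}^{\infty}\Big\{\chi_{i}\,e^{-sA}\Delta_{i}G\,dW\otimes Y_{j}^{s}+Y_{i}^{s}\otimes\chi_{j}\,e^{-sA}\Delta_{j}G\,dW\Big\}ds .
\end{align*}
The It\^o correction $c_{ij}$ does not depend on $x$, because $\chi_{i}$ and $\chi_{j}$ do not and the covariance of $GW$ is translation invariant. From \eqref{Ys},
\begin{equation}\label{Hb}
\nm{H_{ij}}_{L^{\infty}}\lesssim\delta^{2}\lambda_{j}^{2\alpha-2m},\qquad
\nm{E_{ij}[f]}_{L^{\ell}}\lesssim\delta^{2}\lambda_{j}^{2\alpha-2m}\sum_{k\leq j}\lambda_{k}\nm{\Delta_{k}f}_{L^{\ell}} .
\end{equation}

Every term of \eqref{H} has spectrum in $\{|\xi|<\lambda_{j+7}\}$, so $\mathcal{R}_{l}$ annihilates it unless $j\geq l-8$. Write $\sum_{(l)}$ for the sum over $|i-j|\leq4$ and $j\geq l-8$, and define
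\[
q_{l}\triangleq\mathcal{R}_{l}\sum\nolimits_{(l)}H_{ij},\qquad\mathcal{M}_{l}\triangleq\mathcal{R}_{l}\sum\nolimits_{(l)}M_{ij}.
\]
We apply $\mathcal{R}_{l}$ to \eqref{H}, which removes $c_{ij}$, and write $b_{j}=b_{l}+(b_{j}-b_{l})$. The result is
\begin{equation}\label{q}
dq_{l}+B(b_{l},q_{l})\,dt=\big(D_{l}[u]-\mathcal{R}_{l}(Y\odot Y)\big)dt+d\mathcal{M}_{l},
\end{equation}
with
\[
D_{l}[f]\triangleq\sum\nolimits_{(l)}\Big\{\Le[S_{l-4}f\cdot\nabla,\mathcal{R}_{l}]H_{ij}+\mathcal{R}_{l}E_{ij}[f]-\mathcal{R}_{l}\big((S_{j-4}f-S_{l-4}f)\cdot\nabla H_{ij}\big)\Big\}.
\]
For the first term we use Lemma \ref{lem:comm} with $p=\infty$. The last term is in divergence form, so the derivative on $H_{ij}$ costs only a factor $\lambda_{l}$, while $S_{j-4}f-S_{l-4}f$ contains only frequencies $\gtrsim\lambda_{l}$. Thus \eqref{Hb} gives
\begin{align}
\nm{q_{l}}_{L^{\infty}}&\lesssim\delta^{2}\lambda_{l}^{1+2\alpha-2m}\leq\delta^{2}\lambda_{l}^{-\beta-\epsilon_{0}},\label{qb}\\
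\nm{D_{l}[f]}_{L^{\ell}}&\lesssim\delta^{2}\lambda_{l}\sum_{j\geq l-8}\lambda_{j}^{2\alpha-2m}\sum_{k\leq j+4}\lambda_{k}\nm{\Delta_{k}f}_{L^{\ell}}\nonumber\\
&\lesssim\delta^{2}\sum_{k}\lambda_{l}\lambda_{k}\max\{\lambda_{l},\lambda_{k}\}^{2\alpha-2m}\nm{\Delta_{k}f}_{L^{\ell}} .\label{Db}
\end{align}

We next estimate the martingale. We have $\nm{\mathcal{R}_{l}}_{L^{2}\to L^{\infty}}\lesssim\lambda_{l}^{2}$ and $\nm{e^{-sA}\Delta_{i}G}_{L^{2}\to L^{2}}\lesssim\lambda_{i}^{\sigma+m-1}$. Hence, for fixed $x$, the integrand of $\mathcal{M}_{l}(x)$ is a linear map on $L^{2}$ of norm at most
\begin{equation}\label{Mb}
C\delta\lambda_{l}^{2}\sum_{j\geq l-8}\lambda_{j}^{\alpha+\sigma-m-1}\lesssim\lambda_{l}^{1+2\alpha-m}.
\end{equation}
To cancel $\mathcal{M}_{l}$, let $\zeta_{l}$ solve
\begin{equation}\label{zeta}
d\zeta_{l}+(b_{l}\cdot\nabla\zeta_{l}+\mathcal{L}_{l}\zeta_{l})\,dt=-\tilde\chi_{l}\,d\mathcal{M}_{l},\qquad\zeta_{l}(0)=-q_{l}(0),
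\end{equation}
where $\tilde\chi_{l}\triangleq\chi(|\zeta_{l}|_{l}/(\delta\lambda_{l}^{-\beta}))$. For small $\delta$, \eqref{qb} and $\frac2p\leq\epsilon_{0}$ give $|\zeta_{l}(0)|_{l}\leq\delta\lambda_{l}^{-\beta}$. Lemma \ref{lem:spde}, \eqref{qb} and \eqref{Mb} then give $\E\nm{\zeta_{l}(t)}_{L^{p}}^{p}\lesssim\lambda_{l}^{-(\beta+\epsilon_{0})p}$, and
\begin{equation}\label{off2}
|\zeta_{l}(t)|_{l}\leq2\delta\lambda_{l}^{-\beta},\qquad\Pb(\tilde\chi_{l}(t)<1)\lesssim_{\delta}\lambda_{l}^{2-p\epsilon_{0}} .
\end{equation}
Only finitely many $q_{l}$, $D_{l}$ and $\zeta_{l}$ are nonzero.

\subsubsection{Truncation of the remaining force}
Let $\theta=(\theta_{j})_{j\geq0}$ be any sequence of continuous vector fields with
\begin{equation}\label{ball}
\nm{\theta_{j}(t)}_{L^{\infty}}\leq\delta\lambda_{j}^{-\beta}\qquad\text{for all }j,t.
\end{equation}
We associate with it
\[
\rho_{j}\triangleq\eta_{j}+\zeta_{j}+\theta_{j},\qquad v_{j}\triangleq\Pi_{j}\rho_{j}+q_{j},\qquad v\triangleq\sum_{j}v_{j},\qquad w\triangleq u-v .
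\]
The field $v_{j}$ has spectrum in $\{\lambda_{j}/4\leq|k|\leq4\lambda_{j}\}$. By \eqref{etab}, \eqref{qb}, \eqref{off2} and \eqref{ball},
\begin{equation}\label{vb}
\nm{v_{j}}_{L^{\infty}}\lesssim\delta\lambda_{j}^{\alpha},\qquad\nm{v}_{\Ho^{-\alpha}}\lesssim\delta,\qquad\nm{v-Y}_{\Ho^{\beta}}\lesssim\delta .
\end{equation}
Set $\mathcal{K}_{j}[f]\triangleq\Le[S_{j-4}f\cdot\nabla,\Pi_{j}]\rho_{j}$, and define $\Phi\triangleq\Phi^{0}+\Phi^{1}$ by
\begin{align*}
\Phi^{0}&\triangleq\Le\dv(v\otimes v-Y\odot Y)+\sum_{j}\big(Aq_{j}-B(S_{j-4}v,v_{j})+\mathcal{K}_{j}[v]+D_{j}[v]\big),\\
\Phi^{1}&\triangleq\sum_{j}\big(B(v_{j},S_{j-4}w)+\mathcal{K}_{j}[w]+D_{j}[w]\big).
\end{align*}
In both series the $j$-th term has spectrum in $\{\lambda_{j}/8\leq|k|\leq8\lambda_{j}\}$.

\begin{lemma}\label{lem:Phi}
For $\ell\in[2,\infty]$ and $j\geq0$,
\[
\nm{\Delta_{j}\Phi^{0}}_{L^{\infty}}\lesssim\delta^{2}\lambda_{j}^{1+2\alpha},\qquad
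\nm{\Delta_{j}\Phi^{1}}_{L^{\ell}}\lesssim\delta\lambda_{j}^{\alpha}\sum_{k}\min\{\lambda_{j},\lambda_{k}\}\nm{\Delta_{k}w}_{L^{\ell}} .
\]
\end{lemma}
\begin{proof}
The difference $Y\otimes Y-Y\odot Y$ is a sum of paraproducts whose $j$-th terms have spectrum in an annulus of size $\lambda_{j}$ and are $O(\delta^{2}\lambda_{j}^{2\alpha})$. The difference $v\otimes v-Y\otimes Y$ is $O(\delta^{2})$ in $\Ho^{-\alpha}$ by \eqref{prod} and \eqref{vb}. This bounds the first term of $\Phi^{0}$. Lemma \ref{lem:comm}, used with the exponent $p$ for $\eta_{j}+\zeta_{j}$ and with $\infty$ for $\theta_{j}$, gives
\[
\nm{\mathcal{K}_{j}[f]}_{L^{\ell}}\lesssim\delta\lambda_{j}^{\alpha}\nm{\nabla S_{j-4}f}_{L^{\ell}}.
\]
Together with \eqref{qb} and \eqref{vb}, this shows that $Aq_{j}$, $B(S_{j-4}v,v_{j})$ and $\mathcal{K}_{j}[v]$ are $O(\delta^{2}\lambda_{j}^{1+2\alpha})$. Because $1+3\alpha<2m$, the series \eqref{Db} converges for $f=v$ and gives $\nm{D_{j}[v]}_{L^{\infty}}\lesssim\delta^{3}\lambda_{j}^{2+3\alpha-2m}\leq\delta^{3}\lambda_{j}$.

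For $\Phi^{1}$, the term $B(v_{j},S_{j-4}w)=\Le(v_{j}\cdot\nabla S_{j-4}w)$ obeys the same bound as $\mathcal{K}_{j}[w]$. Since $2m-2\alpha>1$, the weight in \eqref{Db} is at most $\min\{\lambda_{l},\lambda_{k}\}$, which takes care of $D_{j}[w]$.
\end{proof}

Let $\Theta_{j}$ be the nearest-point projection of $\mathbb{R}^{2}$ onto the closed disc of radius
\[
\tau_{j}\triangleq c_{0}\delta\lambda_{j}^{2m-\beta}
\]
centered at the origin. It is $1$-Lipschitz and $|\Theta_{j}(\xi)|\leq\min\{|\xi|,\tau_{j}\}$.

\begin{lemma}\label{lem:theta}
There is an adapted sequence $\theta$ satisfying \eqref{ball} such that
\begin{equation}\label{theta}
\partial_{t}\theta_{j}+b_{j}\cdot\nabla\theta_{j}+\mathcal{L}_{j}\theta_{j}=-\Theta_{j}(\Delta_{j}\Phi),\qquad\theta_{j}(0)=0,\qquad j\geq0 .
\end{equation}
Almost surely, $v$, $w$ and $\Phi$ are smooth in $x$, locally uniformly in $t$.
\end{lemma}
\begin{proof}
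We argue pathwise on $[0,T]$; in this proof constants may depend on $T$ and on the path. Given $\theta$ satisfying \eqref{ball}, compute $\Phi$ and solve the linear equations \eqref{theta}. By \eqref{maxp} and the choice of $\tau_{j}$, the new sequence again satisfies \eqref{ball}.

To compare two sequences, note that
\begin{align}
\Phi={}&\Le\dv(v\otimes v-Y\odot Y)\nonumber\\
&+\sum_{j}\big(Aq_{j}+D_{j}[u]+\mathcal{K}_{j}[u]-B(S_{j-4}v,v_{j})+B(v_{j},S_{j-4}(u-v))\big),\label{Phi2}
\end{align}
where $Y$, $q_{j}$ and $D_{j}[u]$ do not involve $\theta$. Let $\mathfrak{d}(t)\triangleq\sup_{j}\lambda_{j}^{\beta}\nm{\theta_{j}(t)-\theta_{j}'(t)}_{L^{\infty}}$, so that $\nm{v-v'}_{\Ho^{\beta}}\lesssim\mathfrak{d}$. By \eqref{prod}, \eqref{vb} and Lemma \ref{lem:comm},
\[
\nm{\Delta_{j}(\Phi-\Phi')}_{L^{\infty}}\lesssim(1+\nm{u}_{\Ho^{-\alpha}})\lambda_{j}^{1+\alpha}\,\mathfrak{d}.
\]
By \eqref{maxp}, the distance between the two new sequences at time $t$ is at most
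\[
C\int_{0}^{t}(t-s)^{-\frac{1+\alpha+\beta}{2m}}\mathfrak{d}(s)\,ds .
\]
The kernel is integrable by \eqref{adm}. Hence the Picard iterates starting from zero, which are adapted, converge on $[0,T]$ to a solution.

Suppose that $\sup_{t\leq T}\nm{\theta_{j}}_{L^{\infty}}\lesssim\lambda_{j}^{-s}$ for some $s>0$; this holds for $s=\beta$. Since $u$ is smooth and $\eta_{j},\zeta_{j},q_{j},D_{j}$ vanish for large $j$, \eqref{Phi2} gives $\nm{\Delta_{j}\Phi}_{L^{\infty}}\lesssim\lambda_{j}^{1-s}$. Then \eqref{maxp} improves $s$ to $s+2m-1$. Iterating proves smoothness.
\end{proof}

From now on $\theta$ is this solution. For any field $f$ we have
\[
\Pi_{j}(b_{j}\cdot\nabla f)=B(b_{j},\Pi_{j}f)-\Le[b_{j}\cdot\nabla,\Pi_{j}]f.
\]
We apply $\Pi_{j}$ to \eqref{eta}, \eqref{zeta} and \eqref{theta}, and add \eqref{q}. This gives
\begin{align}
&dv_{j}+(Av_{j}+B(b_{j},v_{j}))\,dt\nonumber\\
&\qquad=\big(\mathcal{K}_{j}[u]+Aq_{j}+D_{j}[u]-\mathcal{R}_{j}(Y\odot Y)-\Pi_{j}\Theta_{j}(\Delta_{j}\Phi)\big)dt\nonumber\\
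&\qquad\quad+\chi_{j}\Delta_{j}G\,dW+(1-\tilde\chi_{j})\,d\mathcal{M}_{j}.\label{v}
\end{align}
Moreover, $u=v+w$ implies
\[
B(u,u)-\sum_{j}B(b_{j},v_{j})=B(w,w)+\mathcal{H}+B(v,v)+\sum_{j}\big(B(v_{j},S_{j-4}w)-B(S_{j-4}v,v_{j})\big),
\]
where
\[
\mathcal{H}\triangleq\sum_{k}\big(B(\Delta_{k}w,V_{k})+B(V_{k},\Delta_{k}w)\big),\qquad V_{k}\triangleq\sum_{j\leq k+3}v_{j}.
\]
We subtract the sum over $j$ of \eqref{v} from \eqref{eq} and use \eqref{Phi2} and $\Phi=\sum_{j}\Pi_{j}\Delta_{j}\Phi$. We arrive at
\begin{equation}\label{w}
dw+(Aw+B(w,w)+\mathcal{H}+F)\,dt=d\mathcal{N},\qquad w(0)=S_{j_{0}-1}\uin,
\end{equation}
with
\begin{align*}
F&\triangleq\sum_{j}\Pi_{j}F_{j},\qquad F_{j}\triangleq\Delta_{j}\Phi-\Theta_{j}(\Delta_{j}\Phi),\\
d\mathcal{N}&\triangleq\sum_{j}\big((1-\chi_{j})\Delta_{j}G\,dW-(1-\tilde\chi_{j})\,d\mathcal{M}_{j}\big).
\end{align*}

\subsubsection{Energy and enstrophy}
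We estimate $\mathcal{H}$, $F$ and $\mathcal{N}$ in turn.

The product $\Delta_{k}w\otimes V_{k}$ has spectrum in a ball of radius $O(\lambda_{k})$ and $L^{2}$ norm $O(\delta\lambda_{k}^{\alpha}\nm{\Delta_{k}w}_{L^{2}})$. For $s\in\{0,1\}$ the index $s+1-m$ is positive, and $1+\alpha<2m$. Therefore
\begin{equation}\label{Hest}
\nm{\mathcal{H}}_{H^{s-m}}\lesssim\delta\nm{w}_{H^{s+1-m+\alpha}}\leq\delta\nm{w}_{H^{s+m}},\qquad s\in\{0,1\}.
\end{equation}

Since $1+2\alpha<2m-\beta$, Lemma \ref{lem:Phi} gives $\nm{\Delta_{j}\Phi^{0}}_{L^{\infty}}\leq\tau_{j}/2$ for all $j$ once $\delta$ is small. Consequently, for every $\ell\in[2,\infty)$ we have pointwise
\begin{equation}\label{excess}
|F_{j}|^{2}=(|\Delta_{j}\Phi|-\tau_{j})_{+}^{2}\leq(|\Delta_{j}\Phi^{1}|-\tau_{j}/2)_{+}^{2}\leq(\tau_{j}/2)^{2-\ell}|\Delta_{j}\Phi^{1}|^{\ell}.
\end{equation}
We use \eqref{excess} twice. First take $\ell=2$. We have $\sum_{k}\min\{\lambda_{j},\lambda_{k}\}\nm{\Delta_{k}w}_{L^{2}}\lesssim\lambda_{j}^{1-m}\nm{w}_{H^{m}}$ and $\alpha<2m-1$, so Lemma \ref{lem:Phi} gives
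\begin{equation}\label{F0}
\nm{F}_{H^{-m}}^{2}\lesssim\delta^{2}\sum_{j}\lambda_{j}^{2\alpha+2-4m}\nm{w}_{H^{m}}^{2}\lesssim\delta^{2}\nm{w}_{H^{m}}^{2}.
\end{equation}
Next take $\ell=r$. By Bernstein's inequality and interpolation,
\[
\sum_{k}\lambda_{k}\nm{\Delta_{k}w}_{L^{r}}\lesssim\sum_{k}\lambda_{k}^{2-2/r}\nm{\Delta_{k}w}_{L^{2}}\lesssim\nm{w}_{L^{2}}^{1-\vartheta}\nm{w}_{H^{1+m}}^{\vartheta}.
\]
Hence Lemma \ref{lem:Phi} and \eqref{r} give
\begin{align}
\nm{F}_{H^{1-m}}^{2}&\lesssim\delta^{2}\sum_{j}\lambda_{j}^{2(1-m+\alpha)-(r-2)(2m-\alpha-\beta)}\nm{w}_{L^{2}}^{r(1-\vartheta)}\nm{w}_{H^{1+m}}^{r\vartheta}\nonumber\\
&\lesssim\nm{w}_{L^{2}}^{r(1-\vartheta)}\nm{w}_{H^{1+m}}^{r\vartheta}.\label{F1}
\end{align}

Let $\Xi(t)$ be the squared Hilbert-Schmidt norm, with values in $H^{1}$, of the integrand of $\mathcal{N}$. By \eqref{hyp} and \eqref{Mb},
\[
\Xi^{1/2}\lesssim\sum_{j}\lambda_{j}^{3}\big(1_{\{\chi_{j}<1\}}+1_{\{\tilde\chi_{j}<1\}}\big).
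\]
The probabilities in \eqref{off1} and \eqref{off2} are $\lesssim_{\delta}\lambda_{j}^{-4\kappa n}$ by our choice of $p$. Minkowski's inequality in $L^{\kappa n}(\Pb)$ therefore yields
\begin{equation}\label{Xi}
\sup_{t\geq0}\E\,\Xi(t)^{\kappa n/2}\lesssim_{\delta}1 .
\end{equation}

Now let $\mathcal{E}_{s}\triangleq\nm{w}_{H^{s}}^{2}$ for $s\in\{0,1\}$. As $w$ is smooth and the dimension is two,
\[
\langle B(w,w),w\rangle=\langle B(w,w),\Delta w\rangle=0 .
\]
We apply It\^o's formula to \eqref{w} and use \eqref{Hest}, \eqref{F0} and \eqref{F1}. Since $r\vartheta<2$, Young's inequality gives
\[
2\nm{w}_{H^{1+m}}\nm{F}_{H^{1-m}}\leq\tfrac12\nm{w}_{H^{1+m}}^{2}+C\nm{w}_{L^{2}}^{\kappa}.
\]
Fixing $\delta$ small enough, we obtain
\begin{align*}
d\mathcal{E}_{0}+\nm{w}_{H^{m}}^{2}\,dt&\leq\Xi\,dt+dN_{0},\\
d\mathcal{E}_{1}+\nm{w}_{H^{1+m}}^{2}\,dt&\leq(C\mathcal{E}_{0}^{\kappa/2}+\Xi)\,dt+dN_{1},
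\end{align*}
where $N_{s}$ is a continuous local martingale with $d\langle\langle N_{s}\rangle\rangle\leq4\mathcal{E}_{s}\Xi\,dt$.

We have $\mathcal{E}_{s}\leq\nm{w}_{H^{s+m}}^{2}$. By It\^o's formula and Young's inequality, the drifts of $\mathcal{E}_{0}^{\kappa n/2}$ and $\mathcal{E}_{1}^{n}$ are bounded above by
\[
-\mathcal{E}_{0}^{\kappa n/2}+C\Xi^{\kappa n/2}\qquad\text{and}\qquad-\mathcal{E}_{1}^{n}+C\mathcal{E}_{0}^{\kappa n/2}+C\Xi^{n},
\]
respectively. Thus the drift of $\mathcal{V}\triangleq\mathcal{E}_{1}^{n}+2C\mathcal{E}_{0}^{\kappa n/2}$ is at most $-\frac12\mathcal{V}+C'(1+\Xi^{\kappa n/2})$. By localization, optional stopping and \eqref{Xi},
\begin{equation}\label{V}
\E\mathcal{V}(t)\leq e^{-t/2}\mathcal{V}(0)+C,\qquad\Pb\Big(\sup_{t\leq T}\mathcal{V}(t)>L\Big)\leq\frac{\mathcal{V}(0)+CT}{L}.
\end{equation}
Moreover, $\nm{w(0)}_{H^{1}}\lesssim\lambda_{j_{0}}^{1+\alpha_{0}}R$ and $\lambda_{j_{0}}\lesssim_{\delta}R^{1/(\alpha_{1}-\alpha_{0})}$, so $\mathcal{V}(0)\leq CR^{\gamma}$ for some $\gamma$.

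Finally, $\nm{w}_{\Ho^{0}}\lesssim\nm{w}_{H^{1}}$. By \eqref{vb},
\[
\nm{u}_{\Ho^{-\alpha}}\lesssim1+\mathcal{E}_{1}^{1/2},\qquad\nm{u}_{\Ho^{-\alpha_{0}}}\lesssim\nm{Y}_{\Ho^{-\alpha_{0}}}+1+\mathcal{E}_{1}^{1/2}.
\]
The first bound and \eqref{V} prove \eqref{tail}. For $t\geq1$, \eqref{etab} gives
\[
\E\nm{Y(t)}_{\Ho^{-\alpha_{0}}}^{p}\lesssim\sum_{j}\lambda_{j}^{2-\alpha_{0}p}\big(e^{-c_{0}\lambda_{j}^{2m}}\lambda_{j}^{\alpha_{1}p}+\lambda_{j}^{\sigma p}\big)\lesssim1 .
\]
Since $p\geq n$, the second bound and \eqref{V} prove \eqref{mom}. This completes the proof of Proposition \ref{prop}. \qed

\section{Proof of Theorem \ref{thm:mix}}\label{sec:mix}
For $f,f'\in\Ho^{-\alpha_{0}}$ set $d_{t}(f,f')\triangleq\sup_{\Gamma}|P_{t}(f,\Gamma)-P_{t}(f',\Gamma)|$, the supremum being over Borel sets. We follow the familiar pattern of a Girsanov coupling (cf. \cite{GMR17}) combined with a state-dependent drift argument (cf. \cite{MT09}).

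\subsection{Proof of Theorem \ref{thm:mix} assuming Proposition \ref{prop:doeblin}}
\begin{proposition}\label{prop:doeblin}
For every $L>0$ there is $\epsilon_{L}>0$ such that $d_{1}(f,f')\leq1-\epsilon_{L}$ whenever $\nm{f}_{\Ho^{-\alpha_{0}}},\nm{f'}_{\Ho^{-\alpha_{0}}}\leq L$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:mix} assuming Proposition \ref{prop:doeblin}]
Let $\mathcal{W}(f,f')\triangleq e+\nm{f}_{\Ho^{-\alpha_{0}}}+\nm{f'}_{\Ho^{-\alpha_{0}}}$. By \eqref{mom} there are $C_{1}\geq2$ and $C_{2}$ with the following property: at all times $t\geq t_{\ast}-1$, where $t_{\ast}\triangleq C_{1}\log\mathcal{W}(f,f')$, the solutions starting from $f$ and $f'$ have expected norm at most $C_{2}$. If they are run independently, both have norm at most $2C_{2}$ at time $t_{\ast}-1$ with probability at least $\frac14$. Hence
\[
d_{t_{\ast}}(f,f')\leq1-\epsilon',\qquad\epsilon'\triangleq\epsilon_{2C_{2}}/4.
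\]
Let $(\xi,\xi')$ be a coupling of the two laws at time $t_{\ast}$ with $\Pb(\xi\neq\xi')\leq1-\epsilon'$. Choose $\epsilon\in(0,1)$ so small that $\varkappa\triangleq(e+2C_{2})^{\epsilon}(1-\epsilon')^{1-\epsilon}<1$, and set
\[
Q_{T}\triangleq\sup_{t\leq T}\sup_{f,f'}e^{\epsilon t/C_{1}}\mathcal{W}(f,f')^{-\epsilon}d_{t}(f,f')<\infty .
\]
For $t\leq t_{\ast}$ the expression under the supremum is at most one. For $t_{\ast}<t\leq T$, the Markov property and H\"older's inequality give
\[
d_{t}(f,f')\leq Q_{T}e^{-\epsilon(t-t_{\ast})/C_{1}}\E\big[\mathcal{W}(\xi,\xi')^{\epsilon}1_{\{\xi\neq\xi'\}}\big]\leq\varkappa Q_{T}e^{-\epsilon t/C_{1}}\mathcal{W}(f,f')^{\epsilon}.
\]
Thus $Q_{T}\leq\max\{1,\varkappa Q_{T}\}$, so $Q_{T}\leq1$ for every $T$. Any invariant probability measure $\nu$ has a finite first moment. Integrating in $f'$ against $\nu$ proves \eqref{mix}, which in turn implies uniqueness.
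\end{proof}

\subsection{Proof of Proposition \ref{prop:doeblin}}
We use the pair $(\alpha,\beta)$ of Proposition \ref{prop}. Let $u$ be the solution starting from $f$. By \eqref{tail} there is $L'=L'(L)>\nm{f}_{\Ho^{-\alpha}}$ such that
\[
\tau\triangleq1\wedge\inf\{t:\nm{u(t)}_{\Ho^{-\alpha}}\geq L'\}
\]
equals $1$ with probability at least $\frac34$. Put $U\triangleq u(\cdot\wedge\tau)$. For $K\geq1$ consider the mild form of
\[
\partial_{t}\psi+A\psi+B(U,\psi)+B(\psi,U)+(1-t)^{K}B(\psi,\psi)=0,\qquad\psi(0)=f'-f .
\]
By \eqref{bil} below, this equation has a solution in $\mathcal{X}_{t_{0}}$, where $t_{0}\in(0,1)$ and the norm of the solution are controlled in terms of $L$ alone, independently of $K$. On $[t_{0},1]$, \eqref{prod} and the singular Gronwall inequality bound the solution operator of the linear part in $C([t_{0},1];\Ho^{\beta})$, again in terms of $L$ alone. On this interval the quadratic term carries a factor at most $(1-t_{0})^{K}$. For a large deterministic $K=K(L)$, a contraction argument therefore extends $\psi$ to an adapted solution on $[0,1]$ with $\nm{\psi}_{\mathcal{X}_{1}}\leq C(L)$.

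The field $\varrho\triangleq(1-t)^{K}\psi$ satisfies $\varrho(0)=f'-f$, $\varrho(1)=0$ and
\[
\partial_{t}\varrho+A\varrho+B(U,\varrho)+B(\varrho,U)+B(\varrho,\varrho)=h\triangleq-K(1-t)^{K-1}\psi .
\]
Since $G^{-1}$ is bounded on $L^{2}$ and $2\mu<1$, the integral $\int_{0}^{1}\nm{G^{-1}h}_{L^{2}}^{2}dt$ is bounded by a deterministic constant depending only on $L$. By Girsanov's theorem, $W'\triangleq W+\int_{0}^{\cdot}G^{-1}h\,ds$ is a cylindrical Wiener process on $[0,1]$ under a measure $\mathbf{Q}$ equivalent to $\Pb$. Moreover, $\E^{\mathbf{Q}}(d\Pb/d\mathbf{Q})^{2}\leq C_{L}$ for some $C_{L}\geq1$.

Let $u'$ be the solution starting from $f'$ and driven by $W'$. Put $z^{h}\triangleq\int_{0}^{\cdot}e^{-(\cdot-s)A}h\,ds\in C([0,1];\Ho^{\beta})$. By Lemma \ref{lem:local} and \eqref{prod}, the stochastic objects of $W'$ are
\[
z'=z+z^{h},\qquad\mathfrak{z}'=\mathfrak{z}+B(z,z^{h})+B(z^{h},z)+B(z^{h},z^{h}).
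\]
Expanding the products shows that $y+\varrho-z^{h}$ solves \eqref{mild} for the triple $(f',z',\mathfrak{z}')$ on $[0,\tau]$. By uniqueness $u'=u+\varrho$ on this interval, so $u'(1)=u(1)$ on $\{\tau=1\}$. For every Borel set $\Gamma$, the Cauchy-Schwarz inequality now gives
\[
P_{1}(f,\Gamma)\leq\tfrac14+\Pb(u'(1)\in\Gamma)\leq\tfrac14+\big(C_{L}P_{1}(f',\Gamma)\big)^{1/2}.
\]
Let $\epsilon_{L}\triangleq(16C_{L})^{-1}$. Either $P_{1}(f',\Gamma)>\epsilon_{L}$, or $P_{1}(f,\Gamma)\leq\frac12$. In both cases $P_{1}(f,\Gamma)-P_{1}(f',\Gamma)\leq1-\epsilon_{L}$. \qed

\section{Appendix}
\subsection{Proof of Lemma \ref{lem:local}}
The argument is that of \cite{DD02}; we record the exponents. The Fourier coefficients of $z$ are Ornstein-Uhlenbeck processes, and for $\epsilon\in[0,1]$,
\[
\E|\hat z(t,k)-\hat z(t',k)|^{2}\lesssim|t-t'|^{\epsilon}|k|^{2\sigma-2+2m\epsilon}.
\]
The expectation of $S_{N}z\otimes S_{N}z$ is constant in $x$, so $\mathfrak{z}_{N}\triangleq B(S_{N}z,S_{N}z)$ lies in the second homogeneous Wiener chaos. For $s\in(0,\frac12)$ and $k\neq0$ we have
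\[
\sum_{k_{1}+k_{2}=k,\ k_{1},k_{2}\neq0}|k_{1}|^{2s-2}|k_{2}|^{2s-2}\lesssim|k|^{4s-2}.
\]
Wick's formula then gives, for $N'\geq N$ and small $\epsilon>0$,
\[
\E\big|\Delta_{j}(\mathfrak{z}_{N}-\mathfrak{z}_{N'})(t,x)-\Delta_{j}(\mathfrak{z}_{N}-\mathfrak{z}_{N'})(t',x)\big|^{2}\lesssim|t-t'|^{\epsilon}\lambda_{N}^{-\epsilon}\lambda_{j}^{2+4\sigma+C\epsilon}.
\]
The same bound holds for $S_{N}z$ with $\lambda_{j}^{2\sigma+C\epsilon}$ as the last factor. Gaussian hypercontractivity, Besov embedding and Kolmogorov's criterion yield the stated convergence.

By \eqref{prod}, for $T\leq1$,
\begin{equation}\label{bil}
\Big\lVert\int_{0}^{\cdot}e^{-(\cdot-s)A}B(f,h)\,ds\Big\rVert_{\mathcal{X}_{T}}\lesssim T^{1-\frac{1+\alpha+\beta}{2m}}\nm{f}_{\mathcal{X}_{T}}\sup_{t\leq T}\nm{h(t)}_{\Ho^{-\alpha}},
\end{equation}
and the same bound holds for $B(h,f)$. Similarly,
\[
\nm{e^{-\cdot A}\uin}_{\mathcal{X}_{T}}\lesssim\nm{\uin}_{\Ho^{-\alpha}},\qquad
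\Big\lVert\int_{0}^{\cdot}e^{-(\cdot-s)A}\mathfrak{z}\,ds\Big\rVert_{\mathcal{X}_{T}}\lesssim T^{1-\frac{1+2\alpha+\beta}{2m}}\sup_{t\leq T}\nm{\mathfrak{z}(t)}_{\Ho^{-1-2\alpha}}.
\]
Both powers of $T$ are positive by \eqref{adm}. The contraction principle gives a unique solution of \eqref{mild}, depending continuously on $(\uin,z,\mathfrak{z})$, for a time that is bounded below in terms of their norms. Restarting the argument at later times gives the maximal solution, the blow-up alternative, and continuous dependence on $[0,T]$ for every $T<T^{\ast}$. \qed

\end{document}
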